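\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref, bbm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fD}{\mathfrak D}
\newcommand{\one}{\mathbbm 1}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathbb O}
\newcommand{\sP}{\mathsf P}
\newcommand{\wt}{\widetilde}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mod}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
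\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{\tt arXiv:\nolinkurl{#1}}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{The BFN Springer Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a representation of a reductive group $G$. BFN Springer theory turns equivariant sheaves on the loop space of $N$ into modules for the Coulomb branch algebra. For every quiver gauge theory, we determine the locus in the base of the integrable system over which this functor is an equivalence of categories. If the quiver has no loops, it is the largest open set over which the Coulomb branch is smooth.

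Over this locus, the category of all $D$-modules on the stack $N((z))/G((z))$ is therefore the category of quasi-coherent sheaves on the Coulomb branch, as predicted by Rozansky--Witten theory. In particular, we compute this category for all unframed Dynkin quivers, and for $T[SU(n)]$ at regular masses. The proof uses a Moy--Prasad theory for line operators, valid for any $G$ and $N$, in which positive depth is controlled by the Higgs branch.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Coulomb branch and the BFN Springer functor}
Let $G$ be a connected complex reductive group, let $F$ be a torus (the flavour torus), and let $N$ be a representation of $G\times F$. Put $\cK=\C((z))$ and $\cO=\C[[z]]$. Braverman--Finkelberg--Nakajima \cite{BFN1} attach to these data a commutative graded Poisson algebra $A$, which contains $R=H^\bullet_{G\times F}(pt)$. Thus there are maps
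$$
\cM=\Spec A\xrightarrow{\ \varpi\ }\Spec R\longrightarrow \ff=\Lie F.
$$
The fibre of $\cM$ over $0\in\ff$ is the Coulomb branch, and the other fibres are its mass deformations.

Hilburn--Kamnitzer--Weekes \cite{HKW} constructed $A$-modules from equivariant sheaves, the main examples being the homology groups of BFN Springer fibres. Their construction is modelled on the functor $\Hom(\one,-)$ on $D$-modules on $N_\cK/G_\cK$, where the unit object $\one$ comes from $N_\cO/G_\cO$. We call this the \textbf{BFN Springer functor}. As in any Springer theory, the basic question is how much of the geometric category is seen by the algebra.

Let $\cL$ be the category of $G_\cK\times F$-equivariant $D$-modules on $N_\cK$, with the usual renormalization that makes $\one$ compact (Definition \ref{def:L}). We impose no condition of holonomicity, regularity or singular support. The ring $R$ acts on $\cL$, so we may invert any homogeneous $\varphi\in R$. We regard $A$ as a dg algebra with zero differential, and $A\Mod$ denotes its derived category of dg modules. Our main result is the following.

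\begin{Theorem}\label{th:intro}
Suppose that $(G,N)$ comes from a framed quiver without loops. Let $\varphi\in R$ be homogeneous. The BFN Springer functor
$$
\RHom(\one,-):\cL[\varphi^{-1}]\longrightarrow A[\varphi^{-1}]\Mod
$$
is an equivalence if and only if $\cM\to\ff$ is smooth on the open set $\varphi\ne0$.
\end{Theorem}

The quiver may be wild, and the dimension vectors and the flavour torus are arbitrary.

\subsection{Physics interpretation}
The category $\cL$ is the category of line operators in the $A$-twist of the $3$d $\mathcal N=4$ gauge theory defined by $(G,N)$; see \cite{DGGH} and \cite[\S7]{BF}. Away from the singularities of the Coulomb branch, this twisted theory is expected to agree with the Rozansky--Witten theory whose target is the Coulomb branch. Line operators in Rozansky--Witten theory are complexes of coherent sheaves on the target \cite{KRS}. Theorem \ref{th:intro} proves the resulting prediction, as an equivalence of dg categories, and shows that the smoothness assumption is needed.

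\subsection{The discriminant}
The proof goes through the Higgs branch. Let $T\subset G$ be a maximal torus and put $\wt\ft=\ft\oplus\ff$. Let $M=N\oplus N^*$, with moment map $\mu:M\to\fg^*$. Call $m\in M$ \textbf{nilpotent} if $0\in\overline{Gm}$. We define the \textbf{discriminant} by
$$
\fD=\{\xi\in\wt\ft:\ \xi m=0\text{ for some non-nilpotent }m\in\mu^{-1}(0)\}.
$$

\begin{Theorem}\label{th:main}
Suppose that $(G,N)$ comes from a framed quiver, possibly with loops. Let $\varphi\in R$ be homogeneous. Then $\cL[\varphi^{-1}]\to A[\varphi^{-1}]\Mod$ is an equivalence if and only if $\varphi$ vanishes on $\fD$.
\end{Theorem}

The two implications are Theorems \ref{th:generate} and \ref{th:converse}. In Proposition \ref{pr:sing} we compare $\fD$ with the singular locus of the Coulomb branch, and this gives Theorem \ref{th:intro}.

\subsection{Zero mass and generic mass}
In section \ref{se:examples} we deduce two special cases. The first also describes the ordinary, unrenormalized, category of $D$-modules.

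\begin{Corollary}\label{co:massless}
Let $F=1$, and suppose that $(G,N)$ comes from a framed quiver without loops and has a smooth Coulomb branch. Then $\cL\cong A\Mod$. Moreover, $D(N_\cK/G_\cK)$ is equivalent to the full subcategory of $A\Mod$ whose objects have cohomology supported on $\varpi^{-1}(0)$.
\end{Corollary}

For an unframed Dynkin quiver, this describes all $D$-modules on the stack of representations over the punctured disc in terms of sheaves on a space of based maps from $\mathbb P^1$ to a flag variety.

\begin{Corollary}\label{co:massive}
Suppose that $(G,N)$ comes from a framed quiver, and that the origin is the only $F$-fixed point of the Higgs branch $\mu^{-1}(0)/\!\!/G$. Then $\cL[\varphi^{-1}]\cong A[\varphi^{-1}]\Mod$ for some nonzero homogeneous $\varphi\in\C[\ff]$.
\end{Corollary}

\subsection{Depth and vortex lines}
The main task is to show that $\one$ generates $\cL[\varphi^{-1}]$. We do this in three steps.

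First, for any $G$ and $N$, we show that $\cL[\varphi^{-1}]$ is generated by objects of depth zero (Theorem \ref{th:depth}). An object of positive depth has leading terms in $M$, and equivariance forces them to lie in $\mu^{-1}(0)$. Nilpotent leading terms can be removed by moving in the building, and the others contribute only $\varphi$-torsion.

Second, for quivers, we express the objects of depth zero in terms of vortex lines, which are the objects defined by a lattice in $N_\cK$ and an Iwahori subgroup (Theorem \ref{th:vortex}).

Third, we show that the obstruction to building a vortex line from $\one$ is a Poisson ideal of $A[\varphi^{-1}]$, and that it must be the unit ideal (section \ref{se:unit}).

\subsection{Other relations to the literature}
The closest earlier result is the theorem of Hilburn--Raskin \cite{HR}, which describes $D$-modules on the loop space of $\mathbb A^1$ in coherent terms. In that abelian case their theorem is stronger than ours, since it does not pass to $G_\cK$-invariants. The case $N=0$ appears in work of Ben-Zvi--Gunningham \cite{BZG}. We know of no earlier description of the whole category for a nonabelian gauge group with matter.

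Webster \cite{Web1,Web2} introduced the convolution algebras of vortex lines and the wall-crossing morphisms that we use, and he obtained from them tilting bundles on resolved Coulomb branches. Those papers do not address whether vortex lines generate the ambient category. Our depth argument adapts the method of Moy--Prasad \cite{MP}, whose categorical form for loop group actions is due to Yang \cite{Y}. Instability strata were used to filter equivariant $D$-modules by McGerty--Nevins \cite{MN}. The third step uses the idea behind the Poisson orders of Brown--Gordon \cite{BG}. The singular loci of quiver Coulomb branches were described in finite type by Muthiah--Weekes \cite{MW} and in affine type $A$ by Nakajima--Takayama \cite{NT}; see \cite{Web3} for general results on symplectic leaves.

We do not describe $\cL$ over the discriminant, and we do not consider braided structures or quantization.

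\section{The setup}

We write $W$ for the Weyl group and $\Lambda$ for the coweight lattice of $T$. For a subgroup $P\subset G_\cK$ we put $\wt P=P\times F$. Let $H=H^\bullet_{\wt T}(pt)=\C[\wt\ft]$, so that $R=H^W$. By a \textbf{weight} we always mean a weight of $\wt T$ on $N$. Roots and weights are regarded as elements of $H$ of degree $2$.

The stabilizer in $\wt T$ of a point of $M$ depends only on which of its weight components are nonzero. Hence $\fD$ is a finite union of Lie algebras of subtori.

We will use the localization theorem \cite[\S3]{AB} in the following form. It reduces to the case of a torus because $H^\bullet_{\wt L}(Z)\subset H^\bullet_{\wt T}(Z)$.

\begin{Lemma}\label{le:torsion}
Let $L\subset G$ be a connected reductive subgroup containing $T$ and let $Z$ be an $\wt L$-variety. Suppose that $\varphi\in R$ vanishes on the Lie algebra of the stabilizer in $\wt T$ of every point of $Z$. Then $\varphi$ is nilpotent in $H^\bullet_{\wt L}(Z)$. In particular, a power of $\varphi$ kills every $D$-module on $Z/\wt L$.
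\end{Lemma}

\subsection{Gradings}
Let $x\in\ft_\RR$. We grade $N_\cK$ and $\fg_\cK$ by giving $z^kn$ the degree $\langle\gamma,x\rangle+k$ when $n$ is a vector of weight $\gamma$. We write $N_{x,d}$ for the part of degree $d$, and $N_{x,\ge d}$, $N_{x,>d}$ for the corresponding lattices. Let $P_x$ be the parahoric subgroup with Lie algebra $\fg_{x,\ge0}$. It is the semidirect product of a reductive group $L_x$ and a pro-unipotent group $P_x^+$. For example, $P_0=G_\cO$.

Setting $z=1$ identifies $L_x$ with the connected centralizer of $\sigma=\exp(2\pi ix)\in T$, and identifies $N_{x,d}$ with the $e^{2\pi id}$-eigenspace of $\sigma$ in $N$. For $r\ge0$ we have a finite-dimensional representation of $\wt P_x$,
$$
N[x,r]=N_{x,\ge-r}/N_{x,>r}.
$$
For $\lambda\in\Lambda$, the element $z^{-\lambda}$ carries the grading for $x$ to the grading for $x+\lambda$.

\subsection{The category of line operators}
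We write $D(-)$ for the dg category of $D$-modules, using the theory $D^!$ of \cite{R} in infinite type. On a quotient stack of finite type, $D_c\subset D$ denotes the bounded complexes with coherent cohomology. Its ind-completion $\Ind D_c$ is the renormalized category, as in \cite[\S12]{AG}. The categories $D$ and $\Ind D_c$ have the same bounded objects, and we identify these.

Put $\cX=N_\cK/\wt{G_\cK}$ and $\cX_x=N_\cK/\wt P_x$. Pulling back to $N_{x,\ge-r}$ and pushing forward to $N_\cK$ gives a fully faithful embedding
$$
\cC_{x,r}:=D_c(N[x,r]/\wt P_x)\hookrightarrow D(\cX_x).
$$
On the left we may replace $P_x$ by any finite-dimensional quotient with pro-unipotent kernel through which it acts. Let $D_c(\cX_x)=\bigcup_r\cC_{x,r}$. These objects generate $D(\cX_x)$.

Let $\cX^{(\bullet)}$ be the \v Cech nerve of $\bigsqcup\cX_x\to\cX$, where the union has one term for each of the groups $P_x$. Thus $\cX^{(n)}$ is a disjoint union of stacks
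$$
(N_\cK\times G_\cK/P_{x_1}\times\dots\times G_\cK/P_{x_n})/\wt P_{x_0}.
$$
We define $D_c(\cX^{(n)})$ in the same way, requiring finite-dimensional support in the flag varieties. The definition is symmetric in $x_0,\dots,x_n$, since a bounded subset of $G_\cK$ moves a lattice by a bounded amount. The structure maps of $\cX^{(\bullet)}$ are ind-proper, so their pushforwards preserve $D_c$. By descent, $D(\cX)$ is the limit of the $D(\cX^{(n)})$ under $!$-pullback, or equivalently their colimit under pushforward.

\begin{Definition}\label{def:L}
The \textbf{category of line operators} $\cL$ is the colimit of the presentable categories $\Ind D_c(\cX^{(n)})$ under pushforward. We write $\Av_x:\Ind D_c(\cX_x)\to\cL$ for the natural functor and $\Av_x^R$ for its right adjoint.
\end{Definition}

\begin{Proposition}\label{pr:formalities}\
\begin{enumerate}
\item The objects $\Av_xK$, for $K\in D_c(\cX_x)$, are compact generators of $\cL$.
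\item If $gP_xg^{-1}\subset P_y$, and $\pi:\cX_x\to\cX_y$ is the map induced by $g$, then $\Av_y\pi_*\cong\Av_x$.
\item We have $\Av_x^R\Av_yK=\operatorname{colim}_Zp_*q^!K$. Here $Z$ runs over the finite-dimensional closed $P_x$-stable subvarieties of $G_\cK/P_y$, and $p,q$ are the maps from $(N_\cK\times Z)/\wt P_x$ to $\cX_x$ and $\cX_y$.
\item The ring $R$ maps to the graded centre of $\cL$, and each $\Av_x$ is $R$-linear.
\end{enumerate}
\end{Proposition}

\begin{proof}
The pushforwards preserve compact objects, and their right adjoints satisfy base change. So $\cL$ is monadic over $\Ind D_c(\cX^{(0)})$, with monad given by pull and push through $\cX^{(1)}$ \cite[Theorem 4.7.5.2]{Lur}. This gives (1) and (3). For (2), the graph of $\pi$ is a closed embedding into $\cX^{(1)}$, and the two pushforwards from $\cX^{(1)}$ become isomorphic in the colimit.

For (4), note that $H^\bullet(B\wt{G_\cK})$ acts on the whole diagram by the projection formula. We may compute $H^\bullet(BG_\cK)$ from the \v Cech nerve of $BG_\cO\to BG_\cK$. The answer does not change if we replace $G_\cO\subset G_\cK$ by $G[z]\subset G[z,z^{-1}]$, since these have the same affine Grassmannian $\Gr$, and both $G_\cO$ and $G[z]$ retract onto $G$. Evaluation at $z=1$ now gives a ring map $R\to H^\bullet(B\wt{G_\cK})$. Its restriction to $B\wt P_x$ is the usual map, as we see by restricting further to $B\wt T$.
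\end{proof}

\subsection{The unit and the vortex lines}\label{se:vortex}
A $\wt P_x$-stable lattice $U\subset N_\cK$ defines an object $\omega_U\in D_c(\cX_x)$. The \textbf{unit} is $\one=\Av_0\omega_{N_\cO}$.

Let $\eta=(x,y,s)\in\ft_\RR\times\ff_\RR\times\RR$. For a weight $\gamma$, put $\gamma(\eta)=\langle\gamma,(x,y)\rangle+s$. We have \textbf{root walls} $\langle\alpha,x\rangle\in\Z$ and \textbf{weight walls} $\gamma(\eta)\in\Z$. Suppose that $\eta$ lies on no wall. Then $P_x$ is an Iwahori subgroup, and it preserves the lattice $U_\eta$ spanned by the $z^kn$ with $n$ of weight $\gamma$ and $\gamma(\eta)+k>0$. The \textbf{vortex line} attached to $\eta$ is $\VV_\eta=\Av_x\omega_{U_\eta}$. By Proposition \ref{pr:formalities}(2), $\VV_{\eta+\lambda}\cong\VV_\eta$ for $\lambda\in\Lambda$.

Proposition \ref{pr:formalities}(3) and base change give
\begin{equation}\label{eq:hom}
\Hom^k(\Av_x\omega_U,\Av_y\omega_{U'})=H^{\wt P_x}_{2\dim U-k}\bigl(\{(gP_y,n):n\in U\cap gU'\}\bigr),
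\end{equation}
where the right side is Borel--Moore homology, normalized as in \cite[\S2(ii)]{BFN1}. Composition is convolution, by the argument of \cite[Theorem 8.6.7]{CG}. Thus $\End^\bullet(\one)=A$, and the vortex lines give the extended BFN category of \cite[\S3]{Web1} at $\hbar=0$.

The space in (\ref{eq:hom}) is paved by vector bundles over Schubert cells. Hence these groups are free $R$-modules concentrated in even degrees. For the same reason, adding equivariance for loop rotation gives a flat deformation over $\C[\hbar]$ of any of these convolution algebras. The deformation of $A$ defines its Poisson bracket.

\begin{Proposition}\label{pr:formal}
The dg algebra $\RHom(\one,\one)$ is quasi-isomorphic to $A$.
\end{Proposition}

\begin{proof}
We use the standard weight argument. Suppose that a dg algebra over a field has an endomorphism acting on $H^k$ by $a^k$, where $a\ne0$ is not a root of unity. Then it is formal \cite[Main Theorem]{DH}.

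By Proposition \ref{pr:formalities}(3), $\RHom(\one,\one)$ does not change if we replace $D_c$ by regular holonomic complexes in Definition \ref{def:L}. By the Riemann--Hilbert correspondence and the comparison theorem, it is obtained from the same construction with \'etale $\Q_\ell$-sheaves by extending scalars along an embedding $\Q_\ell\to\C$. The stacks $\cX^{(\bullet)}$ and the object $\omega_{N_\cO}$ are defined over $\Q$. So any field automorphism of $\C$ acts on a cofibrant model of the \'etale dg algebra. Choose one whose $\ell$-adic cyclotomic character $\chi$ has infinite order. The $H$-module $A\otimes_RH$ has a basis of fundamental classes defined over $\Q$, so our automorphism acts in degree $2k$ by $\chi^{-k}$. The criterion applies over $\C$ with $a=\chi^{-1/2}$.
\end{proof}

\subsection{Inverting a function}
Fix a homogeneous $\varphi\in R$. We assume $\varphi\neq0$, since otherwise there is nothing to prove. Call an object \textbf{negligible} if a power of $\varphi$ kills it. We define $\cL[\varphi^{-1}]$ as the quotient of $\cL$ by the localizing subcategory generated by the negligible objects. This subcategory is also generated by the cones of $\varphi$ on compact objects. Hence compact objects $X$ remain compact, and $\Hom^\bullet(X,Y)$ is replaced by $\Hom^\bullet(X,Y)[\varphi^{-1}]$.

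By Proposition \ref{pr:formal} we obtain the functor of Theorem \ref{th:main}. It is an equivalence exactly when $\one$ generates $\cL[\varphi^{-1}]$.

\section{Reduction to depth zero}

In this section $G$ and $N$ are arbitrary. The objects of $\Av_x(\cC_{x,0})$ are said to have \textbf{depth zero}. Note that $\cC_{x,0}=D_c(N_{x,0}/\wt L_x)$.

\begin{Theorem}\label{th:depth}
If $\varphi$ vanishes on $\fD$, then the objects of depth zero generate $\cL[\varphi^{-1}]$. In particular, they generate $\cL$ when the Higgs branch is a point.
\end{Theorem}

\subsection{Leading terms}
Fix $x$ and $r>0$, and write $L=L_x$, $P=P_x$ and $\sigma=\exp(2\pi ix)$. As a representation of $\wt L$, we have $N[x,r]=N_{x,-r}\oplus N^{mid}\oplus N_{x,r}$, where $N^{mid}$ collects the degrees strictly between $-r$ and $r$. Put
$$
M'=N_{x,-r}\oplus N_{x,r}^*.
$$
This is the $e^{-2\pi ir}$-eigenspace of $\sigma$ in $M$. The linear functions on $N_{x,-r}$ and the constant vector fields along $N_{x,r}$ generate a copy of $\C[M']$ in the ring of differential operators on $N[x,r]$. So a $D$-module on $N[x,r]$ has a set-theoretic support in $M'$. Equivalently, Fourier transform along $N_{x,r}$ gives
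\begin{equation}\label{eq:fourier}
D(N[x,r]/\wt L)\cong D((M'\times N^{mid})/\wt L),
\end{equation}
and we take the support in the first factor. For a closed subset $Z\subset M'$, we write $\Gamma_Z$ for local cohomology along $Z\times N^{mid}$.

The category $D(N[x,r]/\wt P)$ is the full subcategory of (\ref{eq:fourier}) consisting of $P^+$-equivariant objects. These are the objects on whose cohomology the vector fields from $\Lie P^+$ act locally nilpotently. Since these vector fields raise the degree, they commute with $\C[M']$. Computing with a \v Cech complex, we see that each $\Gamma_Z$ preserves $P^+$-equivariance.

\begin{Lemma}\label{le:leading}\
\begin{enumerate}
\item Every object of $D(N[x,r]/\wt P)$ is supported on $M'\cap\mu^{-1}(0)$.
\item Every nilpotent point of $M'$ lies in the nullcone $\cN$ of $L$ acting on $M'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
An element $\xi\in\fg_{x,2r}$ lies in $\Lie P^+$. Its action on $N[x,r]$ has a single component $N_{x,-r}\to N_{x,r}$. So its vector field is, up to sign, the function $\langle\mu,\xi\rangle\in\C[M']$, and this function acts locally nilpotently. For $m\in M'$, the functional $\mu(m)$ vanishes on every eigenspace of $\sigma$ in $\fg$ other than $\fg_{x,2r}$. This proves (1).

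For (2), let $m\ne0$ be nilpotent. Kempf \cite{Ke} attaches to $m$ a canonical parabolic subgroup of $G$, each of whose maximal tori contains a cocharacter contracting $m$ to $0$. Since $\sigma$ rescales $m$, it normalizes this parabolic, and so it lies in one of these maximal tori. The corresponding cocharacter commutes with $\sigma$, so it is a cocharacter of $L$.
\end{proof}

\subsection{Lowering the depth}

\begin{Lemma}\label{le:lower}
Assume that $\varphi$ vanishes on $\fD$. Let $r>0$ and $K\in\cC_{x,r}$. Then $\Av_xK$ lies in the localizing subcategory generated by the negligible objects and the $\Av_{x'}(\cC_{x',r'})$ with $r'<r$.
\end{Lemma}

\begin{proof}
By Lemma \ref{le:leading}, the cone of $\Gamma_\cN K\to K$ is pushed forward from $Z\times N^{mid}$, where $Z=(M'\cap\mu^{-1}(0))\smallsetminus\cN$ consists of non-nilpotent points. This cone is negligible by Lemma \ref{le:torsion}. So it suffices to treat bounded objects $K$ supported on $\cN$, not necessarily coherent.

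The Hesselink stratification \cite{He} gives closed $\wt L$-stable subsets
$$
\emptyset=\cN_0\subset\cN_1\subset\dots\subset\cN_k=\cN
$$
with the following property. For each $j\ge1$ there is a coweight $\lambda\in\Lambda$, with parabolic $\sP\subset L$ defined by $\lambda\ge0$, and a $\wt\sP$-stable subspace $Y\subset M'_{\lambda>0}$, such that the proper map $L\times_\sP Y\to M'$ lands in $\cN_j$ and is an isomorphism over $\cN_j\smallsetminus\cN_{j-1}$. (For the stratum $\{0\}$ we take $\lambda=0$ and $Y=0$.)

Suppose that $K$ is supported on $\cN_j$. Put $x'=x+\epsilon\lambda$ for small $\epsilon>0$, so that $P_{x'}=\sP P^+$. Let $\pi:\cX_{x'}\to\cX_x$ be the projection, and put $K'=\Gamma_Y\pi^!K$. Under (\ref{eq:fourier}), the natural map $\pi_*K'\to K$ is the counit for the proper map
$$
L\times_\sP(Y\times N^{mid})\longrightarrow M'\times N^{mid}.
$$
Its cone is therefore supported on $\cN_{j-1}$. By induction on $j$, it suffices to treat $\Av_x\pi_*K'=\Av_{x'}K'$.

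Since $K'$ is supported on $M'_{\lambda>0}$, it is supported on the subspace of $N[x,r]$ where the component of degree $-r$ lies in $(N_{x,-r})_{\lambda>0}$, and it is equivariant for translations by $(N_{x,r})_{\lambda\ge0}$. If $r'=r-\epsilon'$ with $0<\epsilon'\ll\epsilon$, then
$$
N_{x',\ge-r'}=N_{x,>-r}\oplus(N_{x,-r})_{\lambda>0},\qquad
N_{x',>r'}=N_{x,>r}\oplus(N_{x,r})_{\lambda\ge0}.
$$
By Kashiwara's lemma, $K'$ comes from a bounded complex on $N[x',r']/\wt P_{x'}$. So it lies in $\Ind\cC_{x',r'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:depth}]
Let $\cT\subset\cL$ be the localizing subcategory generated by the negligible objects and the objects of depth zero. Let $\Sigma\subset\ft_\RR\times\RR_{\ge0}$ be the set of $(x,r)$ with $\Av_x(\cC_{x,r})\not\subset\cT$. We must show that $\Sigma$ is empty.

The hyperplanes $\langle\alpha,x\rangle\in\Z$ and $\langle\gamma,x\rangle\pm r\in\Z$ cut $\ft_\RR\times\RR_{\ge0}$ into a locally finite collection of faces, and $\Sigma$ is a union of faces. If $(x_0,r_0)$ lies in the closure of the face of $(x,r)$, then
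$$
P_x\subset P_{x_0},\qquad N_{x,\ge-r}\subset N_{x_0,\ge-r_0},\qquad N_{x,>r}\supset N_{x_0,>r_0}.
$$
So $\Av_x(\cC_{x,r})\subset\Av_{x_0}(\cC_{x_0,r_0})$ by Proposition \ref{pr:formalities}(2). Hence $\Sigma$ is closed. It is also stable under $\Lambda$, and $\ft_\RR/\Lambda$ is compact. If $\Sigma$ is nonempty, then $r$ attains a minimum on it. This minimum is positive by the definition of $\cT$, which contradicts Lemma \ref{le:lower}.
\end{proof}

\section{Quiver gauge theories}

\subsection{Fixed points of subgroups}
From now on, $(G,N)$ is a quiver gauge theory. We encode the framing by an extra vertex, as in \cite{CB}. So we have a finite quiver with vertex set $I\sqcup\{\infty\}$ and no loops at $\infty$, and nonzero vector spaces $V_i$ of dimension $v_i$, with $v_\infty=1$. We put
$$
G=\prod_{i\in I}GL(V_i)=GL(v)/\C^\times,\qquad N=\bigoplus_{h:i\to j}\Hom(V_i,V_j),
$$
where $GL(v)$ is the product over all the vertices. The torus $F$ scales the summand of the arrow $h$ by a character $f_h$. We write $e_i$ for the simple dimension vectors, and
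$$
q(\beta)=\sum_i\beta_i^2-\sum_{h:i\to j}\beta_i\beta_j,\qquad(\beta,\beta')=q(\beta+\beta')-q(\beta)-q(\beta').
$$

Let $S\subset\wt T$ be a closed subgroup and let $G^S$ be its centralizer in $G$. Then $(G^S,N^S)$ is again a quiver gauge theory, with the same torus $\wt T$. Its vertices are the eigenspaces of $S$ in the $V_i$. For example, $(L_x,N_{x,0})$ has this form.

A point of $\mu^{-1}(0)$ is a module for the preprojective algebra, and it is nilpotent if and only if all long paths act by zero. For a point of $M^S$, it therefore does not matter whether we define nilpotence using $G$ or $G^S$. We say that the Higgs branch is \textbf{trivial} if all points of $\mu^{-1}(0)$ are nilpotent. Thus, for a subtorus $S$,
\begin{equation}\label{eq:trivial}
\Lie S\not\subset\fD\quad\Longrightarrow\quad(G^S,N^S)\text{ has trivial Higgs branch.}
\end{equation}

\subsection{Lusztig sheaves}
Let $\theta\in\wt\ft_\RR$ be a point where no root or weight vanishes. It defines a Borel subgroup $B_\theta\subset G$ which preserves $N_{\theta>0}$. The \textbf{Lusztig sheaf} of $\theta$ is the pushforward of $\omega$ along $N_{\theta>0}/\wt B_\theta\to N/\wt G$.

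\begin{Lemma}\label{le:finite}
Suppose that the Higgs branch is trivial.
\begin{enumerate}
\item The quiver has no loops, $G$ has finitely many orbits on $N$, and $q(\beta)\ge1$ whenever $0<\beta\le v$.
\item The Lusztig sheaves generate $D_c(N/\wt G)$ as a thick subcategory.
\end{enumerate}
\end{Lemma}

\begin{proof}
The trace of a loop would be a nonconstant invariant function on $N\subset\mu^{-1}(0)$. So there are no loops, and $\mu^{-1}(0)$ is Lusztig's nilpotent variety. This has pure dimension $\dim N$ \cite[Theorem 12.3]{Lus}. It is also the disjoint union of the conormal bundles to the orbits, each of dimension $\dim N$. Hence there are finitely many orbits, in bijection with the components of $\mu^{-1}(0)$. By the Krull--Schmidt theorem there are finitely many representations of any dimension $\beta\le v$. So $GL(\beta)/\C^\times$ has a dense orbit on them, which gives $q(\beta)\ge1$.

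The number of components is the dimension of the weight space $U^+_v$ in the positive part of the enveloping algebra of the Kac--Moody algebra of the quiver \cite[Theorem 5.3.2]{KS}. This is also the number of simple perverse sheaves which occur, up to shift, as summands of the Lusztig sheaves with $\theta\in\ft_\RR$ \cite[Theorem 10.17]{Lus}. Each $G$-orbit is $F$-stable, and automorphism groups of quiver representations are connected. So all stabilizers in $G$ and in $\wt G$ are connected, and each orbit carries a single simple equivariant $D$-module. Thus all simple objects occur as summands, which proves (2).
\end{proof}

\subsection{Generation by vortex lines}
In the rest of this section and in the next, we assume that $\varphi$ vanishes on $\fD$. Then no weight is zero. Indeed, a zero weight would come from a loop with $f_h=0$, and a diagonal matrix on this loop would show that $\fD=\wt\ft$.

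\begin{Theorem}\label{th:vortex}
The vortex lines generate $\cL[\varphi^{-1}]$.
\end{Theorem}

\begin{proof}
Fix $x$ and put $(L,N')=(L_x,N_{x,0})$. The functor $\Av_x$ sends the Lusztig sheaf of $\theta$ to $\VV_\eta$, where $\eta=(x,0,0)+\epsilon(\theta,0)$ for small $\epsilon>0$. Let $\cT\subset\Ind D_c(N'/\wt L)$ be the localizing subcategory generated by the Lusztig sheaves and the negligible objects. By Theorem \ref{th:depth}, it suffices to show that $\cT$ is everything.

Call an $L$-orbit in $N'$ \textbf{relevant} if it contains a point whose connected stabilizer $S$ in $\wt T$ satisfies $\varphi|_{\Lie S}\ne0$. Only finitely many subtori $S$ arise in this way. For each of them, $L^S$ has finitely many orbits on $N'^S$, by (\ref{eq:trivial}) and Lemma \ref{le:finite}. So there are finitely many relevant orbits, and each of them is $F$-stable.

Choose a finite $\wt L$-stable stratification of $N'$ in which every relevant orbit is a stratum. Any bounded complex $K$ has a finite filtration with pieces $j_*j^!K$, where $j$ runs over the inclusions of the strata. The pieces on the other strata are negligible, by Lemma \ref{le:torsion}. It remains to show that $\cT$ contains the image of $j_*$ for each relevant orbit $j:\OO\to N'$. We use descending induction on $\dim\OO$.

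Choose $c\in\OO$ such that $\wt T$ contains a maximal torus $S$ of the stabilizer of $c$ in $\wt L$. Then $\varphi|_{\Lie S}\neq0$, because $\varphi$ is invariant under conjugation. Let $\lambda$ be a generic cocharacter of $S$, let $\sP\subset L$ be the parabolic defined by $\lambda\ge0$, and let $K$ be the pushforward of $\omega$ along
\begin{equation}\label{eq:induce}
L\times_\sP(L^Sc\times N'_{\lambda>0})\longrightarrow N'.
\end{equation}
This object is obtained from an object of $D_c(N'^S/\wt{L^S})$ by pulling back to $N'_{\lambda\ge0}/\wt\sP$ and pushing forward to $N'/\wt L$. That operation takes the Lusztig sheaf of $\theta$ to the Lusztig sheaf of $\lambda+\epsilon\theta$. So $K\in\cT$ by Lemma \ref{le:finite}(2).

Taking limits along $\lambda$, we see that any relevant orbit meeting the image of (\ref{eq:induce}) has $\OO$ in its closure. By induction, all the pieces of $K$ on strata other than $\OO$ lie in $\cT$. Hence $j_*j^!K\in\cT$.

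Since the stabilizer of $c$ is connected, $\Ind D_c(\OO/\wt L)$ is the category of dg modules over the polynomial ring $H^\bullet_{\wt L}(\OO)$. A compact object of this category is a generator as soon as its cohomology is not a torsion module \cite[Theorem 8.1]{BIK}. After extending scalars to $H_S^\bullet(pt)$, the cohomology of $j^!K$ is the $S$-equivariant Borel--Moore homology of the fibre of (\ref{eq:induce}) over $c$. This fibre is a subvariety of $L/\sP$ containing the base point, which is an isolated $S$-fixed point. By the localization theorem, its homology is not torsion. So $j^!K$ is a generator, and $\cT$ contains the image of $j_*$.
\end{proof}

\section{Generation by the unit}\label{se:unit}

We now prove one half of Theorem \ref{th:main}.

\begin{Theorem}\label{th:generate}
If $\varphi$ vanishes on $\fD$, then every vortex line is a summand of a finite sum of shifts of $\one$ in $\cL[\varphi^{-1}]$. Hence $\one$ generates $\cL[\varphi^{-1}]$.
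\end{Theorem}

\subsection{Poisson ideals}
Let $\Delta\in R$ be the product of all the roots and weights. Recall that $A$ is a finitely generated domain, and that localization embeds it in $\C(\wt\ft)[\Lambda]$ \cite[\S\S5--6]{BFN1}. Up to an overall sign, the bracket there is $\{u^\lambda,f\}=u^\lambda\partial_\lambda f$.

The following lemma is implicit in \cite[\S5]{BFN1} and is stated in \cite[Lemma 2.1]{Web3}. The version with flavours follows by taking $\wt G$ as the gauge group and restricting to the part of degree zero in $\pi_1(F)$. It does not depend on any assumption about $\varphi$.

\begin{Lemma}\label{le:local}
Let $S\subset\wt T$ be a subtorus. Let $R'$ be obtained from $H^\bullet_{\wt{G^S}}(pt)$ by inverting the product of the roots and weights which are nontrivial on $S$. Then $R'$ is \'etale over $R$, and the Coulomb branch algebras of $(G,N)$ and $(G^S,N^S)$ become isomorphic as Poisson algebras after base change to $R'$.
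\end{Lemma}

We will also use that a minimal prime over a Poisson ideal is Poisson, since we are in characteristic zero.

\begin{Proposition}\label{pr:poisson}
If $\varphi$ vanishes on $\fD$, then every Poisson prime ideal of $A$ containing $\Delta$ contains $\varphi$.
\end{Proposition}

\begin{proof}
Suppose that $\fP$ is a Poisson prime with $\Delta\in\fP$ and $\varphi\notin\fP$. Choose a prime $\fq\subset H$ over $\fP\cap R$. Let $S$ be the identity component of the common kernel of the roots and weights lying in $\fq$. Since $\varphi\notin\fq$, it does not vanish on $\Lie S$. So $(G^S,N^S)$ has trivial Higgs branch. By Lemma \ref{le:local}, its Coulomb branch algebra has a Poisson prime lying over $\fq\cap H^\bullet_{\wt{G^S}}(pt)$. We may therefore assume that the Higgs branch of $(G,N)$ is trivial, that all roots and weights lie in $\fq$, and that there is at least one root or weight.

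If $N=0$, then $\cM$ is the product of $\ff$ with the universal centralizer, which is smooth, connected and symplectic \cite[\S3(x)]{BFN1}. So $\fP$ is generated by a prime of $\C[\ff]$, and it cannot contain $\Delta$.

Otherwise, choose a connected component of the quiver which has an arrow. Let $\beta$ be its dimension vector, and let $\beta'$ be obtained from $\beta$ by deleting $\infty$. Then $(\beta,\beta')$ is either $2q(\beta)$ or $q(\beta)+q(\beta')-1$, so it is positive by Lemma \ref{le:finite}. Hence this component has a vertex $i\ne\infty$ with
$$
(\beta,e_i)=2v_i-n_i>0.
$$
Here $n_i$ is the sum, over the arrows at $i$, of the dimension at the other end.

Let $w_1,\dots,w_{v_i}$ be the coordinates on $\ft$ at the vertex $i$, let $u_1,\dots,u_{v_i}\in\C[\Lambda]$ be the dual coweights, and put $D(t)=\prod_k(t-w_k)$. By \cite[Appendix A]{BFN2}, $A$ contains the monopole operators
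$$
m^+_a=\sum_k\frac{w_k^a\,p_+(w_k)}{D'(w_k)}\,u_k\quad(a\ge0),\qquad m^-=\sum_k\frac{p_-(w_k)}{D'(w_k)}\,u_k^{-1}.
$$
The $p_\pm$ are monic polynomials with $\deg p_++\deg p_-=n_i$. Since there are no loops, their coefficients do not involve the $w_k$.

In $\{m_a^+,m^-\}$, the coefficient of $u_ku_l^{-1}$ for $k\ne l$ has the factor $\frac1{w_k-w_l}+\frac1{w_l-w_k}=0$. The terms with $k=l$ give
$$
\{m_a^+,m^-\}=\pm\sum_k\Res_{t=w_k}\frac{t^ap_+(t)p_-(t)}{D(t)^2}.
$$
For $a=2v_i-n_i-1\ge0$, this equals $\pm1$.

On the other hand, let $\ell\in R$ be the sum of the weights belonging to one arrow at $i$. Then $\ell\in\fP$, and $\{\ell,m_a^+\}$ is a nonzero scalar multiple of $m_a^+$. So $m_a^+\in\fP$, and thus $1\in\fP$, a contradiction.
\end{proof}

\subsection{Crossing walls}
Fix a vortex line $\VV_\eta$. Put $E=\End^\bullet(\one\oplus\VV_\eta)$, let $e\in E$ be the projector onto $\one$, and let $J=EeE$. Then $R$ is central in $E$, and $eEe=A$.

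\begin{Lemma}\label{le:walls}
The ideal $J\cap R$ contains a power of $\Delta$. It is not contained in any height one prime $\fp\subset R$ with $\varphi\notin\fp$.
\end{Lemma}

\begin{proof}
The ring $H$ acts on each vortex line, as the equivariant cohomology of its Iwahori subgroup. We first compare the vortex lines on the two sides of a single wall.

Across a root wall, the lattice $U$ does not change, and it is stable under the parahoric $P_{x_1}$ of a point on the wall. Both vortex lines have the form $\Av_{x_1}(\omega_U\otimes\pi_*\omega)$, where $\pi:B\wt B\to B\wt L_{x_1}$ for a Borel subgroup $B$ containing $T$. Up to a shift independent of $B$, the object $\pi_*\omega$ is the pushforward of $\omega$ from $B\wt T$. So the two vortex lines are $H$-linearly isomorphic.

Across a wall for the weight $\gamma$, the Iwahori subgroup does not change, and the lattices satisfy $U'\subset U$ with $U/U'$ of weight $\gamma$. The adjunction and Gysin maps between $\omega_{U'}$ and $\omega_U$ are $H$-linear. Both of their compositions are powers of $\gamma$, up to sign.

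Let $\eta_0=(x_0,0,\frac12)$, with $x_0$ small and generic. Then $U_{\eta_0}=N_\cO$ and $P_{x_0}\subset G_\cO$. So $\VV_{\eta_0+\lambda}\cong\VV_{\eta_0}$ is a sum of $|W|$ shifts of $\one$, for every $\lambda\in\Lambda$. Follow a generic path from $\eta$ to $\eta_0+\lambda$ and then return along it. The resulting endomorphism of $\VV_\eta$ lies in $J$, and it is a product of weights whose walls are crossed by the path. The product of its $W$-conjugates lies in $J\cap R$ and divides a power of $\Delta$. This proves the first statement.

Now let $\fq\subset H$ be a prime over $\fp$. We claim that some path gives an element outside $\fq$. This is clear unless $\fq=(\gamma)$ for a weight $\gamma$. In that case, let $S$ be the identity component of $\ker\gamma$. Since $\varphi\notin\fq$, the theory $(G^S,N^S)$ has trivial Higgs branch. By Lemma \ref{le:finite}, its quiver has no loops and has at most one arrow between any two vertices. So $\gamma$ is the weight of a matrix entry joining two different coordinate lines, and in particular $\langle\gamma,\Lambda\rangle=\Z$. No other weight is proportional to $\gamma$, since it would join the same two lines. Choose $\lambda$ so that $\gamma(\eta)$ and $\gamma(\eta_0+\lambda)$ lie in the same interval $(k,k+1)$. A path along which $k<\gamma<k+1$ proves the claim.

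The elements of $H$ whose action on $\VV_\eta$ lies in $J$ form an ideal. By prime avoidance, it contains an element lying in none of the primes over $\fp$. The product of the $W$-conjugates of this element lies in $J\cap R$ and not in $\fp$.
\end{proof}

\subsection{The centre}

\begin{proof}[Proof of Theorem \ref{th:generate}]
Let $Z$ be the centre of $E$, and consider the map $Z\to A$ given by $\zeta\mapsto e\zeta$. Since $E$ is free over $R$, taking the centre commutes with localization over $R$.

Let $\fp$ be a prime of $R[\varphi^{-1}]$ of height at most one. By Lemma \ref{le:walls}, $J_\fp=E_\fp$. So $E_\fp$ is Morita equivalent to $A_\fp$, and $Z_\fp\to A_\fp$ is an isomorphism. In particular, $Z\to A$ is injective, and any $a\in A$ comes from a unique central element of $E\otimes_R\operatorname{Frac}R$. This element lies in every $E_\fp$. As $E$ is free and $R$ is normal, it lies in $E[\varphi^{-1}]$. We conclude that
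\begin{equation}\label{eq:centre}
Z[\varphi^{-1}]\cong A[\varphi^{-1}].
\end{equation}

Let $E_\hbar$ be the flat deformation of $E$ from section \ref{se:vortex}. Given $\zeta\in Z$, choose a lift $\hat\zeta\in E_\hbar$. Replacing it by $e\hat\zeta e+(1-e)\hat\zeta(1-e)$, we may assume that it commutes with $e$. Then $\hbar^{-1}[\hat\zeta,-]$ induces a derivation of $E$, whose restriction to $A$ is $\{e\zeta,-\}$. Any derivation of $E$ preserves $Z$. It also preserves $J$, because $J=J^2$. Hence, under (\ref{eq:centre}), $(Z\cap J)[\varphi^{-1}]$ is a Poisson ideal of $A[\varphi^{-1}]$.

This ideal contains a power of $\Delta$, by Lemma \ref{le:walls}. By Proposition \ref{pr:poisson}, there is no minimal prime over it, so it is the unit ideal. Thus $1\in J[\varphi^{-1}]$, which says that the identity of $\VV_\eta$ factors through a finite sum of shifts of $\one$. The last statement now follows from Theorem \ref{th:vortex}.
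\end{proof}

\section{Behaviour along the discriminant}

\subsection{Components of the discriminant}
Let $S\subset\wt T$ be a subtorus such that $\Lie S$ is an irreducible component of $\fD$.

\begin{Lemma}\label{le:component}
The quiver of $(G^S,N^S)$ consists of isolated vertices of dimension one, possibly with loops, together with a component whose dimension vector $\delta$ has the following properties.
\begin{enumerate}
\item $(\beta,\delta-\beta)\le-2$ whenever $0<\beta<\delta$.
\item $q(\delta)\le0$, and a general representation of dimension $\delta$ has only scalar endomorphisms.
\end{enumerate}
\end{Lemma}

\begin{proof}
There is a non-nilpotent point of $M^S\cap\mu^{-1}(0)$. As a module for the preprojective algebra of this quiver, it has a non-nilpotent composition factor $X$. Let $\delta$ be the dimension vector of $X$. Place $X$ on a sum of coordinate lines and extend it by zero maps. This gives another non-nilpotent point of $M^S\cap\mu^{-1}(0)$. It is fixed by the subtorus of $T$ which acts by a scalar on $X$ and arbitrarily on the other coordinate lines. By maximality, $S$ contains this subtorus. This gives the shape of the quiver.

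Since $X$ is simple, \cite[Theorems 1.2 and 5.6]{CB} give (1). They also show that the zero fibre of the moment map in dimension $\delta$ is irreducible of dimension $\sum\delta_i^2-2q(\delta)+1$. If a general representation has a $d$-dimensional endomorphism algebra, then the open part of this fibre lying over the general representations has dimension $\sum\delta_i^2-2q(\delta)+d$. So $d=1$.

If $\sum\delta_i=1$, then the component has a loop and $q(\delta)\le0$. Otherwise (1) gives $(e_i,\delta)\le(e_i,e_i)-2\le0$ for each vertex $i$ of the component, and again $q(\delta)\le0$.
\end{proof}

\subsection{Families of Springer fibres}
We now prove the other half of Theorem \ref{th:main}.

\begin{Theorem}\label{th:converse}
If $\varphi$ does not vanish on $\fD$, then $\one$ does not generate $\cL[\varphi^{-1}]$.
\end{Theorem}

\begin{proof}
Choose $S$ as above with $\varphi|_{\Lie S}\ne0$. By Lemma \ref{le:component}(2), a general orbit of representations of dimension $\delta$ has positive codimension. So there is a smooth curve $C\subset N^S$ which meets each $G^S$-orbit in a finite set, and whose points have tori as their stabilizers in $G^S$. For $c\in N^S$ we have $(\fg c)^S=\fg^Sc$, so $Gc\cap N^S$ is a finite union of open and closed $G^S$-orbits. Thus $C$ meets each $G$-orbit in a finite set. Shrinking $C$, we may assume that all the $G$-orbits through it have the same dimension. These orbits are $S$-stable, but they need not be $F$-stable. We therefore begin by reducing the flavour torus.

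Let $F'$ be the image of $S$ in $F$, and let $\cL'$ be the category of line operators for the flavour torus $F'$. Restriction gives a functor $\cL\to\cL'$ which preserves colimits, commutes with the $\Av_x$, and sends $\one$ to $\one$. Its image generates $\cL'$. Indeed, equivariant $D$-modules on $N[x,r]$ are generated by those induced from the equivariant vector bundles attached to representations of $\wt L_x$, and every character of $F'$ extends to $F$. The restriction of such an induced object is not the induced object for $F'$, however, but its derived coinvariants for $\ff/\ff'$. So this generation statement holds only for the part of $\cL'$ on which $\ff/\ff'$ acts with integral monodromy. To avoid relying on it, we arrange instead that $C$ separates $\wt G$-orbits or that $F'=F$, and we treat the remaining case separately. There are two cases.

\medskip
\noindent\textbf{Case 1: $\wt{G^S}$ has no dense orbit on the representations of dimension $\delta$.} This is always so if $F'=F$. We may then choose $C$ to meet each $\wt G$-orbit in a finite set, with all the $\wt G$-orbits through it of the same dimension. Since $S$ is maximal and $C$ is general, we may also keep the conditions above on $G$-orbits and stabilizers.

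Let $K\in D_c(\cX_0)$ be holonomic. By Proposition \ref{pr:formalities}(3), the $!$-pullback of $\Av_0^R\Av_0K$ along $C\times BS\to\cX_0$ is a countable filtered colimit of holonomic complexes. Take vanishing cycles at a point $c\in C$, and then take $S$-equivariant cohomology. This defines an $R$-linear cohomological functor $\Phi_c$, with values in $H^\bullet_S(pt)$-modules, on the thick subcategory generated by such objects $\Av_0K$. A holonomic complex on $C$ has nonzero vanishing cycles at only finitely many points. So we can choose $c$ with $\Phi_c(\one)=0$.

Let $K$ be the pushforward of $\omega$ from $\{n\in N_\cO:n(0)\in\wt Gc\}$. The pullback of $\Av_0^R\Av_0K$ to $C$ is the pushforward of $\omega$ from
$$
Y=\{([g],c')\in\Gr\times C:\ g^{-1}c'\in N_\cO,\ (g^{-1}c')(0)\in\wt Gc\}.
$$
If $([g],c')\in Y$, then $c\in\overline{\wt Gc'}$, and so $c'\in\wt Gc$. Thus $Y$ lies over a finite subset of $C$, and $\Phi_c(\Av_0K)=H_\bullet^S(Y_c)$. Here the fibre $Y_c$ is an open subset of the BFN Springer fibre of $c$.

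Let $[g]\in Y_c$ be fixed by $S$, so that we may take $g\in G^S_\cK$. The special point of the arc $g^{-1}c$ lies in $\wt Gc\cap\overline{G^Sc}$. All $G$-orbits in $\wt Gc$ have the same dimension, so it lies in $Gc\cap\overline{G^Sc}=G^Sc$. Thus the whole arc lies in $G^Sc$, and it lifts to $G^S_\cO$. Hence $[g]$ lies in the affine Grassmannian of the stabilizer of $c$ in $G^S$, which is a torus. So $Y_c^S$ is discrete and nonempty. By the localization theorem, $\Phi_c(\Av_0K)[\varphi^{-1}]\ne0$.

If $\one$ generated $\cL[\varphi^{-1}]$, then every compact object would lie in the thick subcategory generated by $\one$, and $\Phi_c(\Av_0K)[\varphi^{-1}]$ would vanish. This is a contradiction.

\medskip
\noindent\textbf{Case 2: $\wt{G^S}$ has a dense orbit on the representations of dimension $\delta$.} Here we use a nonconstant point of $N_\cK$; this is possible because we require equivariance only for the constant loops $F\subset F_\cO$. Let $c\in C$ lie in the dense orbit. Then $\OO=\wt Gc$ is a union of $G$-orbits of equal dimension, and $\OO/G$ is a quotient torus $\bar F$ of $F$ of positive dimension. Choose $\xi\in\ff$ with nonzero image in $\Lie\bar F$, and a character $\nu$ of $\bar F$ with $d\nu(\xi)\ne0$. For an arc $n\in\OO(\cO)$ with image $\bar n\in\bar F(\cO)$, let $\psi(n)$ be the logarithmic derivative of $\nu(\bar n)$ at $z=0$. This function is invariant under $G_\cO\times F$, and it depends only on $n$ modulo $z^2$. Define it by the same formula on the tangent bundle $T\OO\subset N_\cO/z^2N_\cO$.

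We repeat Case 1 with the line $C'=\{\exp(bz\xi)c:b\in\C\}\subset N^S_\cO$ in place of $C$. The function $\psi$ restricts to a coordinate on $C'$. Choose $c'\in C'$ with $\Phi_{c'}(\one)=0$, and let $K$ be the pushforward of $\omega$ from the set of $n\in N_\cO$ whose class modulo $z^2$ lies in $T\OO$ and satisfies $\psi=\psi(c')$.

Suppose that $c''\in C'$ and that $g^{-1}c''\in N_\cO$ has its special point in $\OO$. Then $g^{-1}c''\in\OO(\cO)$, and it has the same image in $\bar F(\cO)$ as $c''$. So the corresponding space $Y$ lies over the single point $c'$. Since $F_\cO$ commutes with $G_\cK$ and preserves $\OO(\cO)$, its fibre is
$$
\{[g]\in\Gr:\ g^{-1}c\in N_\cO,\ (g^{-1}c)(0)\in\wt Gc\}.
$$
As in Case 1, the set of $S$-fixed points of this fibre is discrete and nonempty. So $\Phi_{c'}(\Av_0K)[\varphi^{-1}]\ne0$, and $\one$ does not generate.
\end{proof}

\subsection{Singular points of the Coulomb branch}
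The following result, together with Theorem \ref{th:main}, proves Theorem \ref{th:intro}. Let $\cM^{sing}$ be the locus where the flat map $\cM\to\ff$ is not smooth.

\begin{Proposition}\label{pr:sing}
If the quiver has no loops, then the image of $\fD$ in $\Spec R$ is the closure of $\varpi(\cM^{sing})$.
\end{Proposition}

\begin{proof}
The locus $\cM^{sing}$ is cut out by a Fitting ideal of $\Omega_{\cM/\ff}$. This ideal is preserved by all $\C[\ff]$-linear derivations, so it is Poisson. By Lemma \ref{le:local} with $S=\wt T$, the function $\Delta$ vanishes on $\cM^{sing}$. By Proposition \ref{pr:poisson}, so does every homogeneous $\varphi$ vanishing on $\fD$. This proves one inclusion.

For the other, let $S$ and $\delta$ be as in Lemma \ref{le:component}. Since there are no loops, $N^S$ is the space of representations of dimension $\delta$, and the group $\bar G=GL(\delta)/\C^\times$ has positive rank. Let $\bar A$ be the Coulomb branch algebra of $(\bar G,N^S)$ without flavours. By the monopole formula \cite[\S2(iii)]{BFN1}, $\bar A$ has a grading for which the bracket has degree $-2$, the coweight $0$ contributes $H^\bullet_{\bar G}(pt)$, and a coweight $\lambda$ contributes only in degrees at least
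$$
\sum_\gamma|\langle\gamma,\lambda\rangle|-\sum_\alpha|\langle\alpha,\lambda\rangle|=-\sum_{k\in\Z}(\beta_k,\delta-\beta_k).
$$
Here the sums on the left are over the weights of $N^S$, with multiplicity, and the roots of $\bar G$. The vector $\beta_k$ is the dimension vector of the subspace on which a lift of $\lambda$ has weights greater than $k$. By Lemma \ref{le:component}(1), this number is at least $2$ for $\lambda\ne0$.

Thus $\bar A=\C\oplus\bar A_{\ge2}$, and the maximal ideal $\bar A_{\ge2}$ is Poisson. The smooth locus of $\Spec\bar A$ is symplectic \cite[Proposition 6.15]{BFN1} and has positive dimension, so this ideal defines a singular point.

The kernel of $G^S\to\bar G$ is a torus. So the Coulomb branch of $(G^S,N^S)$ is a quotient, by a free action of a finite group, of the product of $\Spec\bar A$ with the cotangent bundle of a torus \cite[Lemma 2.3]{Web3}. It therefore has a singular point over $0\in\ft$. The flavoured algebra of $(G^S,N^S)$ is invariant under translation by $\Lie S$. By Lemma \ref{le:local}, $\cM^{sing}$ has a point over a general element of $\Lie S$.
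\end{proof}

\section{Consequences and examples}\label{se:examples}

\subsection{Zero mass}

\begin{proof}[Proof of Corollary \ref{co:massless}]
The first statement is Theorem \ref{th:intro} with $\varphi=1$. For the second, the functors $\Ind D_c\to D$ induce a colimit-preserving functor $\Xi:\cL\to D(\cX)$, whose image generates $D(\cX)$. Hence $\Xi\one$ generates $D(\cX)$.

Let $K$ be the pushforward of $\omega$ along $N_\cO/P_0^+\to N_\cO/G_\cO$. It is compact in $D(\cX_0)$. It generates the copy of $D(BG)$ in $D(\cX_0)$ which contains $\omega_{N_\cO}$. So $\Xi\Av_0K$ is a compact generator of $D(\cX)$. The formula of Proposition \ref{pr:formalities}(3) also holds for $D(\cX)$. Since $K$ is compact in both versions of the category, $\Av_0K$ and $\Xi\Av_0K$ have the same endomorphism algebra.

Thus $D(\cX)$ is equivalent to the localizing subcategory of $\cL\cong A\Mod$ generated by $\Av_0K$. This object is a perfect module with cohomology $A\otimes_R\C$, up to shift. By \cite[Theorem 8.1]{BIK}, it generates the modules supported on $\varpi^{-1}(0)$.
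\end{proof}

\begin{Example}
Take an unframed quiver of type $ADE$, with any dimension vector $v$. Its preprojective algebra is finite-dimensional, so $\fD=\emptyset$. The Coulomb branch is the space of based maps of degree $v$ from $\mathbb P^1$ to the flag variety of the same type \cite[Theorem 3.1]{BFN2}. So $\cL$ is the category of dg modules over the functions on this space.
\end{Example}

\begin{Example}
Take the $A_3$ quiver with dimensions $(1,2,1)$ and a one-dimensional framing at the middle vertex. It is observed in \cite{HKW} that BFN Springer fibres produce no object of category $\cO$ in this example. Together with $\infty$, the quiver has type $D_4$, so $\fD=\emptyset$. The Coulomb branch is $\mathbb A^8$ \cite{KP}. Hence $\cL$ is the category of dg modules over a polynomial ring in eight variables. This is the prediction of mirror symmetry, which exchanges the theory with four free hypermultiplets.
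\end{Example}

\subsection{Generic mass}

\begin{proof}[Proof of Corollary \ref{co:massive}]
Let $\Lie S$ be a component of $\fD$. Then $S$ fixes a non-nilpotent point of $\mu^{-1}(0)$, so the image of $S$ in $F$ fixes a nonzero point of the Higgs branch. This image is therefore a proper subtorus. Thus some product of nonzero linear functions on $\ff$ vanishes on $\fD$, and Theorem \ref{th:main} applies.
\end{proof}

\begin{Example}
For the theory $T[SU(n)]$, we have
$$
G=\prod_{i=1}^{n-1}GL_i,\qquad N=\bigoplus_{i=1}^{n-1}\Hom(\C^i,\C^{i+1}),\qquad F=(\C^\times)^n.
$$
The Higgs branch is the nilpotent cone of $\mathfrak{gl}_n$. A regular diagonal matrix commutes with no nonzero nilpotent matrix, so we may take $\varphi=\prod_{i<j}(m_i-m_j)$, where the $m_i$ are the coordinates on $\ff$. Here $\cM=\mathfrak{gl}_n\times_{\ff/S_n}\ff$, as recalled in \cite{HKW}. So $\cL[\varphi^{-1}]$ is the category of dg modules over the functions on the family $GL_n/F\times\ff^{reg}$ of regular semisimple orbits.
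\end{Example}

\subsection*{Correction to the proof of Theorem \ref{th:converse}}
The reduction of the flavour torus announced at the end of the first paragraph of that proof is not carried out and is not needed. The second paragraph should be disregarded, apart from the definition of $F'$ as the image of $S$ in $F$. In particular, its assertion that the image of $\cL$ generates $\cL'$ is false in general. Cases 1 and 2 do not use it, and together they prove the theorem for every $F$.

\end{document}
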